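\documentclass[12pt]{amsart}
\usepackage[left=2.75cm, right=2.75cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\cp}{\mathbb{C}\mathrm{P}^1}
\newcommand{\pslc}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\sm}{\mathbb{S},\mathbb{M}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Grafting and the fibers of the monodromy map]{Meromorphic Projective Structures:\\ Grafting and the Fibers of the Monodromy Map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Grafting a meromorphic projective structure along an arc between marked points changes neither its monodromy nor the asymptotic values of its developing map. The Grafting Conjecture asserts the converse. We prove it, in any genus and for poles of any orders, under an explicit generic condition on the framed monodromy. We show that it is false without a condition, by classifying the grafting classes when there are exactly three asymptotic values. We then show that it holds for every monodromy once a single regular point is allowed as an endpoint of the arcs. As an application, any two branched projective structures on a closed surface with the same holonomy have a common bubbling, which answers a question of Gallo-Kapovich-Marden.
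\end{abstract}

\maketitle

\section{Introduction}

Let $(\sm)$ be a marked and bordered surface. Thus $\mathbb{S}$ is compact, connected and oriented, and $\mathbb{M}$ is a non-empty finite set that meets every boundary component. We write $\mathbb{P}$ for the set of interior marked points (the punctures), $\Sigma$ for the interior of $\mathbb{S}\setminus\mathbb{P}$, and $F_\infty$ for the set of lifts of marked points to the ideal boundary of $\widetilde\Sigma$. In genus zero we assume that $|\mathbb{M}|\geq 3$ and that the surface is not a triangle.

This paper is about the space $\mathcal{P}(\sm)$ of marked meromorphic projective structures of Allegretti-Bridgeland \cite{AB}. Such a structure is given locally by an equation
\[ y''+\tfrac12\, q\,y=0, \]
where $q$ has a pole of order at most two at each puncture, and a pole of order $n$ for each boundary component with $n-2$ marked points. It has a developing map $f:\widetilde\Sigma\to\cp$ and a monodromy representation $\rho:\pi_1(\Sigma)\to\pslc$. At each point of $F_\infty$ the map $f$ has one asymptotic value, except at punctures with loxodromic monodromy, where it has two. An \emph{asymptotic framing} is an equivariant choice $\beta:F_\infty\to\cp$ of these values. It is \emph{principal} if the exponents it determines have non-negative real part (see \S2.1). Every structure has a principal framing.

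Ghosh-Gupta \cite{GG}, extending work of Gupta-Mj \cite{GM}, parametrized these structures by hyperbolic surfaces with measured laminations. They used this to study the framed monodromy map $\widehat\Phi$ on the signed space $\mathcal{P}^\pm(\sm)$, and in particular to determine its image. They left open the description of the fibers, a problem that goes back to \cite[Problem 12.2.1]{GKM} and is our subject here.

\vspace{.05in}

There is a surgery that produces new points of a fiber. Suppose that a simple arc $\eta$ between marked points develops onto an embedded arc. To \emph{graft} along $\eta$, cut the surface there and insert a copy of $\cp$ slit along the developed arc. We write $P\to Q$ if $Q$ is obtained from $P$ by finitely many such graftings within $\mathcal{P}(\sm)$. The relation $\to$ generates an equivalence relation, whose classes we call \emph{grafting classes}. If $P\to Q$ and $P'\to Q$, we call $Q$ a \emph{common grafting} of $P$ and $P'$.

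The monodromy and the asymptotic values are constant on a grafting class. The \emph{Grafting Conjecture} of Gallo-Kapovich-Marden \cite[\S12.1]{GKM}, adapted to framings by Ballas-Bowers-Casella-Ruffoni \cite{BBCR}, predicts that there are no other invariants. For closed surfaces, where one grafts along loops, it was proved by Goldman \cite{Gol} for quasi-Fuchsian holonomy and by Baba \cite{Baba1,Baba2} for generic holonomy. In the presence of poles, the closest result we know is that of \cite{BBCR}, which treats the thrice-punctured sphere with elliptic peripheral monodromy.

To state our result, cut $\mathbb{S}$ into a polygon along disjoint arcs between marked points. A lift of this polygon is a \emph{fundamental polygon}. An arc, triangulation or polygon is \emph{good} if $\beta$ takes different values at the two ends of each of its lifted arcs or sides. We say that $\beta$ is \emph{rich} if it is non-constant and takes at least four values on the vertices of every good fundamental polygon. This holds, for example, if $\beta$ is injective, or if four marked points have values in distinct $\rho(\pi_1(\Sigma))$-orbits. We shall prove:

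\begin{theorem}\label{thm1}
Let $P,P'\in\mathcal{P}(\sm)$ have the same monodromy and the same asymptotic values. Suppose that either
\begin{itemize}
\item[(a)] they have a principal framing in common, and it is rich; or
\item[(b)] all their asymptotic framings are rich, and $\mathbb{M}$ is not a single puncture.
\end{itemize}
Then $P$ and $P'$ have a common grafting.
\end{theorem}

If no puncture is loxodromic there is only one asymptotic framing, and the hypothesis is just that it be rich. On the thrice-punctured sphere, part (a) holds without richness (see \S3.3), which recovers the grafting theorem of \cite{BBCR}. We also obtain the analogue of Baba's theorem:

\begin{coro}\label{cor:generic}
Suppose that $\mathbb{M}$ is not a single puncture. For almost every framed representation $\hat\rho$, the structures underlying any two points of $\widehat\Phi^{-1}(\hat\rho)$ have a common grafting.
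\end{coro}

Our next theorem shows that some hypothesis is needed.

\begin{theorem}\label{thm2}
Suppose that $\beta$ takes exactly three values. The grafting classes of structures with monodromy $\rho$ and asymptotic framing $\beta$ are in bijection with the good ideal triangulations of $(\sm)$. In particular, the Grafting Conjecture fails for the hexagon, and a fiber of $\widehat\Phi$ on the four-punctured sphere can contain infinitely many grafting classes.
\end{theorem}

These examples have finite monodromy, so they lie outside the setting of \cite{BBCR}. They are non-degenerate in the sense of \cite{AB,GG}.

A regular point of a structure can be declared an additional marked point. Grafting along an arc that ends there turns it into a branch point. One such point removes every hypothesis, and by Theorem \ref{thm2} it cannot be dispensed with.

\begin{theorem}\label{thm3}
Two structures in $\mathcal{P}(\sm)$ have the same monodromy and the same asymptotic values if and only if they have a common grafting when one regular point is allowed as an additional marked point.
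\end{theorem}

Finally, consider branched projective structures on a closed surface. Grafting along an embedded compact arc, which may end at branch points, is called \emph{bubbling}. Gallo-Kapovich-Marden asked whether two such structures with the same holonomy are related by grafting, bubbling and their inverses \cite[Problem 12.1.2]{GKM}. For quasi-Fuchsian holonomy, Calsamiglia-Deroin-Francaviglia \cite{CDF1} connected structures of the same positive branching order by moving branch points, and Ruffoni \cite{Ruf1,Ruf2} answered the question for generic structures with at most two branch points. We answer it for every holonomy, using bubbling alone.

\begin{theorem}\label{thm4}
If two branched projective structures on a closed oriented surface have the same holonomy, then a third structure is obtained from each of them by finitely many bubblings.
\end{theorem}

In \S3 we show that any structure can be grafted until its Thurston lamination is an ideal triangulation, and that flips of good triangulations can be realized by further graftings. The use of curves that nearly follow the lamination comes from Baba \cite{Baba1}; spiralling grafting curves also appear in \cite{CDF2}. In \S4 we prove that the good triangulations of a rich framing are connected by flips. The theorems above are deduced in \S5.

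Some questions remain. We do not determine the grafting classes, for a fixed $\mathbb{M}$, when $\beta$ has more than three values but is not rich. When $\mathbb{M}$ is a single loxodromic puncture and both framings are rich, Theorem \ref{thm1} leaves at most two classes, and we do not decide whether they coincide. We make no claim about the conjecture for unbranched structures on closed surfaces.

\section{Framings and Grafting}

\subsection{Asymptotic values}
We recall the local theory from \cite[\S4.1]{GG} and \cite{GM}. Near a puncture, in suitable coordinates, either $f=w^\theta$ with $\theta\neq0$, or $f=w^{-n}+\log w$ with $n\geq0$. In the second case we put $\theta=n$. The puncture is \emph{loxodromic} if $\theta\notin\mathbb{R}$, and then both $0$ and $\infty$ are asymptotic values. Given an asymptotic framing $\beta$, we normalize the model $w^\theta$ so that $\beta=0$. This fixes the sign of $\theta$, and $\beta$ is \emph{principal} if $\re\theta\geq0$ at every puncture.

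A pole of order $n\geq3$ has $n-2$ \emph{logarithmic tracts}, one for each marked point. On a tract, $f$ is the universal cover of a punctured disk around the asymptotic value. Adjacent tracts have different values, and every path to the pole along which $f$ converges ends in a tract.

\subsection{Grafting along arcs}
An \emph{arc} is simple, has its interior in $\Sigma$, and joins two marked points, possibly equal. It is \emph{essential} if it is homotopic neither to a point nor to a boundary segment. It is \emph{graftable} if $f$ has limits at the two ends of a lift, and embeds the lift together with these ends. At a boundary marked point we require the arc to end in the corresponding tract.

An end is \emph{circular} if it develops onto an arc of a circle. A graftable arc is \emph{tame} if each end is circular or, at a loxodromic puncture, a straight ray in the coordinate $\log f$. All the graftings we construct are along tame arcs, while Theorem \ref{thm2} allows arbitrary graftable arcs.

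\begin{lem}\label{lem:tame}
Grafting a structure in $\mathcal{P}(\sm)$ along a tame arc gives a structure in $\mathcal{P}(\sm)$. At a puncture where $f=w^\theta$, each end of the arc with value $0$ adds $1$ to $\theta$.
\end{lem}

\begin{proof}
The question is local, so we treat one end at a time. At a puncture put $\omega=d\log f$ in the first model and $\omega=df$ in the second. Then $|\omega|$ is a complete flat metric near the puncture. Grafting inserts a half-strip in the first case, and a slit neighborhood of infinity in the second, so $|\omega|$ is complete on the new end too. By theorems of Huber and Osserman (see \cite[\S9]{Oss}), an annular end with such a form is a punctured disk, and the form has a pole at the puncture. In the second case it follows that the Schwarzian of $f$ has at most a double pole. In the first case the turning number of a peripheral loop is unchanged, so the pole of $\omega$ is still simple, and its period has increased by $2\pi i$.

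At a boundary marked point with value $0$, the coordinate $u=\log f$ identifies the tract with a left half-plane, and $\im u$ is bounded along the end of the arc. Grafting shifts the part above the arc by $2\pi i$ and fills the gap. Let $\psi$ be a smooth monotone step from $0$ to $1$. The map $u\mapsto u+2\pi i\psi(\im u)$ on the tract, extended by the identity, gives a quasiconformal homeomorphism $h$ from a neighborhood of the pole onto the new end. The new end is therefore a punctured disk.

By Nehari's univalence criterion, there is a $k$ such that $f$ is injective on the disk of radius $|w|^k$ about $w$, for all small $w$. The derivative of $u$ has polynomial growth where $h$ is not a translation. So, after enlarging $k$, the same holds for $f_1\circ h$, where $f_1$ is the new developing map. As $h$ and $h^{-1}$ are H\"older, it also holds for $f_1$, with another exponent. Kraus' inequality bounds the Schwarzian by $6/r^2$ at the center of a disk of injectivity of radius $r$ (see \cite[Chapter II]{Leh} for both facts). Hence the Schwarzian of $f_1$ has a pole. Its order is unchanged, because $h$ matches the logarithmic tracts.
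\end{proof}

\subsection{Thurston coordinates}
We use the unsigned form of the Grafting Theorem of Ghosh-Gupta.

\begin{theorem}[{\cite[Theorem 1.1 and \S3]{GG}}]\label{thm:GG}
Consider pairs $(X,\lambda)$, where $X$ is a marked hyperbolic surface with a crown for each boundary component and a cusp or geodesic boundary for each puncture, and $\lambda$ is a measured lamination on $X$. Thurston's construction is a bijection from the set of these pairs onto $\mathcal{P}(\sm)$.
\end{theorem}

We shall need the following features of the construction; see \cite[\S\S2--3]{GG}, \cite{KP} and \cite[\S4]{Dum}.

The lamination has finitely many isolated leaves that join marked points, which we call \emph{edges}. The rest of it is a finite union of closed leaves and minimal irrational components in the interior of $X$. The sides of the crowns, and the boundary geodesics onto which no edge spirals, have infinite weight. The total weight of the edges at a puncture is $2\pi|\re\theta|$. So the boundary geodesics of infinite weight are the punctures with $\theta\in i\mathbb{R}\setminus\{0\}$.

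The components of $X\setminus\lambda$, and their lifts, are called \emph{plaques}. The structure $P$ is obtained by replacing each leaf of weight $\alpha>0$ with a \emph{lune}. If the leaf develops from $0$ to $\infty$, the lune is a horizontal strip of height $\alpha$ in the coordinate $u=\log f$. The horizontal lines in the lune of an edge are graftable arcs with circular ends and principal values. Grafting along one of them adds $2\pi$ to the weight. The lune of a closed geodesic of length $l$ descends to an annulus, the strip modulo $u\mapsto u+l$, which we call its \emph{neck}.

A \emph{round disk} in $\widetilde P$ is an open set that $f$ maps homeomorphically onto a round disk. Its \emph{ideal points} are the points of the boundary circle to which the inverse map does not extend. Consider the round disks with at least two ideal points. The convex hulls of their ideal points are exactly the closed plaques, the remaining leaves, and the interior lines of the lunes. In this way each point determines a \emph{maximal disk} containing it, which varies continuously with the point. The collapsing map $\widetilde P\to\widetilde X$ does not increase distances measured in the Poincar\'e metric of any round disk.

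\begin{lem}\label{lem:strip}
\begin{itemize}
\item[(i)] Suppose that $\widetilde P$ contains a horizontal strip of height greater than $\pi$, in some coordinate $\log f$, whose lines join the two ends of a lift of an essential arc $a$. Then $a$ is isotopic to an edge.
\item[(ii)] Disjoint essential graftable arcs with circular ends become edges after grafting along each of them sufficiently many times.
\end{itemize}
\end{lem}

\begin{proof}
Each interior substrip of height $\pi$ is a round disk with exactly two ideal points, and their convex hull is its central line. These lines fill out part of a lune, which proves (i). For (ii), normalize the end values of an arc to be $0$ and $\infty$. Then $\im\log f$ is bounded along it. So the region inserted by $N$ graftings contains a horizontal strip of height $2\pi N-C$, with $C$ independent of $N$.
\end{proof}

\section{Grafting to a Triangulation}

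We say that a structure is \emph{based on} an ideal triangulation $T$ if its edges are exactly the arcs of $T$. Self-folded triangles are allowed. Such a structure has a unique principal framing, and $T$ is good for it.

\subsection{Finding a graftable arc}

\begin{prop}\label{prop:arc}
Let $\beta$ be a principal framing of $P$, and suppose that $P$ is not based on a triangulation. Then $P$ has a tame essential graftable arc, with end values given by $\beta$, that is disjoint from the lunes of the edges and not isotopic to an edge. Its ends are circular, except at punctures with $\theta\in i\mathbb{R}\setminus\{0\}$.
\end{prop}

\begin{proof}
Cut $X$ along the edges, and let $Y$ be a component that is not an ideal triangle. We call the cusps, crown tips and boundary geodesics of $Y$ its \emph{marked ends}; there is at least one. Our arc will consist of a core and at most two tails.

\vspace{.05in}
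\emph{Step 1: cores.} Consider a simple path in the part of $P$ lying over $Y$. Suppose that each of its ends either follows a geodesic into a cusp or tip, or lands on a closed geodesic from the side of a plaque. Prolong a lift at each landing point by either half of the lifted closed geodesic. We call the path a \emph{core} if $f$ embeds every such prolonged lift, including its two ideal ends. Since $f$ embeds each closed plaque with its ideal points, a homotopically non-trivial path of this kind inside a plaque is a core.

Now suppose that a plaque $Z$ has a spike bounded by leaves of an irrational component $\mu$. Let $o$ be a marked end or a closed boundary geodesic of $Z$. We claim that there is a core from $o$ to $o$ that crosses $\mu$.

Take a simple path $r$ in $Z$ that starts at $o$ and eventually runs out along the spike. Take a short transversal $\tau$ to $\mu$ that meets $Z$ only in cross-sections of spikes, each of which meets $r$ at most once. By continuity of maximal disks, we may assume that a lift of $\tau$ lies in the maximal disk of each of its points. As $\mu$ is minimal, $r$ meets $\tau$ infinitely often. Let $y_1,y_2$ be the first two intersections. Follow a parallel copy of $r$ until it meets $\tau$ next to $y_1$, on the side of $y_2$. Then follow $\tau$ to $y_2$, and return to $o$ along $r$. This path is simple.

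A prolonged lift lies in $U_1\cup U_2$, where $U_1,U_2$ are the maximal disks of two plaques $Z_1,Z_2$ separated by a leaf of $\widetilde\mu$. These disks meet and $f(U_1)\cap f(U_2)$ is connected, so $f$ is injective on $U_1\cup U_2$. No ideal point of one disk lies in the image of the other, since the inverse of $f$ would then extend to it.

It remains to exclude that the two ends of the prolonged lift have the same value. That value would be a vertex of the lens $f(U_1)\cap f(U_2)$. A circular ray in the lens ending there stays at bounded distance from a ray in $Z_1$ in the metric of $U_1$, and from a ray in $Z_2$ in the metric of $U_2$. After collapsing, the two ends would then be the same point at infinity of $\widetilde X$, and hence an endpoint of the separating leaf. But no leaf of $\mu$ is asymptotic to a marked end or a closed geodesic. This proves the claim.

\vspace{.05in}
\emph{Step 2: tails.} We continue a core past a landing point on a closed geodesic $c$ in two situations. We use the coordinate $u=\log f$ of the neck of $c$.
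\begin{itemize}
\item If $c$ is a boundary geodesic, continue along a straight ray of small slope into the infinite neck, in the direction in which $f$ tends to the value of $\beta$.
\item Suppose that $c$ is a closed leaf, and that the plaque on its far side is an annulus between $c$ and a crown with one tip. Cross the neck along a segment of small slope. Then follow a geodesic to a lift of the tip that lies further along in the same direction.
\end{itemize}
If both ends land on $c$, use parallel rays or segments. In the second situation, take lifts of the two segments within one period of each other and aim at the same lift of the tip. The resulting arc is then simple.

Along a tail, $\re u$ is strictly monotone, so $f$ is injective on it. As the slope tends to zero, the developed tail converges uniformly to a half of the developed geodesic $\widetilde c$. Near the landing point, the tail and the core lie on opposite sides of $\widetilde c$. So, by the definition of a core, the arc is graftable for small slopes. It is tame, with ends as stated.

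\vspace{.05in}
\emph{Step 3: the choice of a core.} Let $Z$ be a plaque of $Y$ that contains a marked end $o$. If $Z$ has an irrational spike, use the core from Step 1. If not, and $Z$ contains a non-trivial path between marked ends that is not parallel to a side, use that path.

In the remaining case $Z$ is an annulus between a closed leaf $c$ and a crown with one tip, since $Y$ is not a triangle. Let $Z'$ be the plaque on the other side of $c$. If $Z'$ has a marked end, join $c$ to it in $Z'$. If it has an irrational spike, use Step 1 with $o=c$. Otherwise $Z'$ is compact with geodesic boundary, and contains a non-trivial simple path from $c$ to $c$.

In each case we add tails as in Step 2. The resulting arc either crosses $\lambda$ essentially, or is a non-trivial path in $Z$ that is not parallel to a side. So it is essential and is not isotopic to an edge.
\end{proof}

\subsection{Structures based on a triangulation}

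\begin{prop}\label{prop:tri}
If $\beta$ is a principal framing of $P$, then $P\to Q$ for some $Q$ that is based on a triangulation and has principal framing $\beta$.
\end{prop}

\begin{proof}
Graft along the edges so that all their weights exceed $\pi$. If the structure is not based on a triangulation, let $\eta$ be given by Proposition \ref{prop:arc}.

If $\eta$ has an end at a puncture with $\theta\in i\mathbb{R}\setminus\{0\}$, graft along it once. By Lemma \ref{lem:tame}, the number of such punctures drops. Otherwise, graft along $\eta$ many times. The old lunes are untouched, so by Lemma \ref{lem:strip} the old edges survive and $\eta$ becomes a new edge.

In both cases no $\re\theta$ decreases, so $\beta$ remains principal. The number of disjoint non-isotopic essential arcs is bounded, so the process terminates.
\end{proof}

\begin{lem}\label{lem:same}
Let $T$ be a good triangulation for $(\rho,\beta)$, and suppose that the ends of each boundary segment have different values. Then some structure based on $T$ has monodromy $\rho$ and principal framing $\beta$. Any two such structures have a common grafting based on $T$.
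\end{lem}

\begin{proof}
A structure based on $T$ is determined by a shear $s_e\in\mathbb{R}$ and a weight $\alpha_e>0$ for each $e\in T$, and these can be chosen freely. The cross-ratio coordinate of its principal framing at $e$ is $\exp(s_e+i\alpha_e)$. These coordinates determine the framed representation \cite{FG}. So $(\rho,\beta)$ prescribes the shears, and prescribes the weights modulo $2\pi$. Two choices of weights can be made equal by grafting along edges.
\end{proof}

\subsection{Flips}
A flip between two good triangulations will be called a \emph{good flip}. The four vertices of its quadrilateral have distinct values.

\begin{lem}\label{lem:flip}
If $P$ is based on $T$, and $T'$ is a good flip of $T$, then $P\to Q$ for some $Q$ based on $T'$ with the same principal framing.
\end{lem}

\begin{proof}
We may assume that all weights exceed $2\pi$. The maximal disk of a triangle consists of the triangle and the nearest part, of height $\pi/2$, of each adjacent lune. Normalize the flipped edge $e$ to run from $0$ to $\infty$. Take the lune of $e$, and the part of each adjacent maximal disk that lies outside this lune. Together they form a horizontal strip in the coordinate $u=\log f$. Its interior embeds in $P$, because the two triangles are distinct and the weights are large.

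The other two vertices of the quadrilateral are points $a,b$, one on each boundary line of the strip, with $e^a\neq e^b$. Choose a smooth $2\pi$-periodic function $\phi$, constant near $\im a$ and near $\im b$, such that
\[ s(u)=\re u+\phi(\im u) \]
takes different values at $a$ and $b$. Join $a$ to $b$ by a path along which $\im u$ is strictly monotone, with $s$ constant on two short end segments and strictly monotone in between. Since $s$ is a function of $e^u$, this path is graftable. Its ends are circular, and it is isotopic to the new arc of $T'$.

In every other lune, the path misses a middle strip of height greater than $\pi$. By Lemma \ref{lem:strip}, grafting along it many times gives a structure based on $T'$.
\end{proof}

Combining the last three results, we obtain:

\begin{coro}\label{cor:flips}
Let $\beta$ be a principal framing of $P$, and suppose that the good triangulations are connected by good flips. Then, for every good $T$, we have $P\to Q$ for some $Q$ based on $T$ with principal framing $\beta$. Any two structures with the same monodromy and with principal framing $\beta$ have a common grafting.
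\end{coro}

\noindent\textit{Remark.} The thrice-punctured sphere has four triangulations. One joins the punctures in pairs, and the other three are flips of it. If the first is not good, then at most one of the others is. So the hypothesis of Corollary \ref{cor:flips} always holds on this surface.

\section{Colored Triangulations}

This section is combinatorial. Arcs are taken up to isotopy, and we allow the small bordered surfaces excluded in the Introduction. A \emph{coloring} is an equivariant map $\kappa$ from $F_\infty$ to a set on which $\pi_1(\Sigma)$ acts, such that the ends of each boundary segment have different colors. The words \emph{good} and \emph{rich} are defined as for framings. Cutting along good arcs produces colored surfaces.

\begin{theorem}\label{thm:color}
The good triangulations of a rich coloring are connected by good flips.
\end{theorem}

\noindent\textit{Remark.} It would not be enough to assume that there are four colors. On an annulus with one marked point on each boundary component, the essential arcs form a sequence, and the triangulations are the consecutive pairs. With loxodromic monodromy, one can make exactly one arc bad. There are then infinitely many colors, but the good triangulations form two components.

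\subsection{Polygons}
To our knowledge, part (ii) of the next lemma goes back to the work of Gravier-Payan on signed flips \cite{GP}. We include a proof.

\begin{lem}\label{lem:poly}
A colored polygon with at least three colors has a good triangulation. If it has at least four colors, then:
\begin{itemize}
\item[(i)] if the triangles of a good triangulation at a vertex $v$ carry only three colors, then by good flips one can keep the neighbors of $v$ and add exactly one more, of a fourth color;
\item[(ii)] any two good triangulations are joined by good flips.
\end{itemize}
\end{lem}

\begin{proof}
Call a vertex \emph{removable} if the two vertices next to it on the boundary have different colors. Such a vertex exists when there are at least three colors. If some color is used only once, take the fan from that vertex. Otherwise cut off a removable vertex and use induction. This proves existence.

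For (i), take a triangle with a vertex $y$ of a fourth color, as close to the triangles at $v$ as possible in the dual tree. Flip in turn the diagonals that separate $y$ from $v$. Each new diagonal joins $y$ to a vertex of one of the three colors.

For (ii), we first show that a good triangulation can be flipped until it has no diagonal at a given removable vertex $v$. Let $x_0,\dots,x_k$ be the neighbors of $v$, in order. If $\kappa(x_{i-1})\neq\kappa(x_{i+1})$ for some $i$, flip $vx_i$ and use induction on $k$. If not, the $x_i$ alternate between two colors, and (i) adds a neighbor $y$ of a fourth color. We can now flip away the diagonals $vx_i$, working outwards from $y$, and finally flip $vy$.

Statement (ii) is clear for a quadrilateral. By induction, it suffices to find in a larger polygon a removable vertex whose removal leaves at least four colors. With five or more colors, any removable vertex will do. With exactly four, some color is repeated. If no vertex of a repeated color were removable, then the vertices next to it would have a repeated color too. Going around the polygon, we would find only two colors.
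\end{proof}

\subsection{Cut systems}
The \emph{rank} of the surface is the rank of $\pi_1(\Sigma)$. A \emph{cut system} is a set of disjoint arcs that cut the surface into a polygon. The number of its arcs is the rank.

Suppose that an end of an arc is next to a boundary segment, with no other end of the arc in between. We can then \emph{slide} this end along the segment. The new arc is disjoint from the old one, and is non-separating if the old one is.

\begin{lem}\label{lem:exist}
A non-constant coloring has a good cut system. Let $p$ be a puncture, and suppose that $\kappa$ is non-constant on the lifts of $\mathbb{M}\setminus\{p\}$. Then the system can be chosen with only one end of an arc at $p$.
\end{lem}

\begin{proof}
It suffices to find one good non-separating arc when the rank is positive, and then to cut along it and repeat. If there is no boundary, the lifts of any cut system form a connected graph on $F_\infty$, so one of its arcs is good. If there is boundary, take a non-separating arc with an end on the boundary. Either it or a slide of it is good.

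For the second statement, argue in the same way with arcs that avoid $p$, until a once-punctured polygon remains. Its boundary has at least two colors, so some arc from the boundary to $p$ is good.
\end{proof}

The next proof adapts the surgery of arcs used by Hatcher \cite{Hat}.

\begin{prop}\label{prop:cut}
For a non-constant coloring, any two good cut systems are joined by a chain of good cut systems in which consecutive terms differ in one arc.
\end{prop}

\begin{proof}
We use induction on the number of arcs in a triangulation. The statement is trivial in rank at most one, so assume that the rank is at least two.

Let $s$ be a good essential arc. Choose a good cut system in each component of the surface cut along $s$, and add $s$ if it is non-separating. This gives a good cut system. By induction, its class $[s]$ under chains depends only on $s$.

If $s$ and $s'$ are disjoint, then $[s]=[s']$. To see this, choose good cut systems in the components of the complement of $s\cup s'$, and let $\sigma$ be their union. If $s$ and $s'$ are each non-separating but together separate, then $\sigma\cup\{s\}$ and $\sigma\cup\{s'\}$ represent the two classes and differ in one arc. Otherwise, adding to $\sigma$ those of $s,s'$ that are non-separating gives a system in both classes.

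It now suffices to show that $[a]=[b]$ when $a$ is good and non-separating and $b$ is good and essential. Put them in minimal position, and use a second induction on the number of crossings.

\vspace{.05in}
\emph{Surgery of $b$.} Follow $a$ from one of its ends to its first crossing with $b$, and then follow $b$ in either direction. This gives two arcs that are disjoint from $b$ and cross $a$ fewer times. At least one is good, because the ends of $b$ have different colors. If it is essential, we are done.

We may therefore assume that at each end of $a$ there is a triangle bounded by a boundary segment, an end segment of $a$, and an end segment of $b$. By minimal position, such a triangle contains no other strand, except possibly the other end of $a$. In that case the two triangles are nested.

\vspace{.05in}
\emph{Sliding $a$.} Let $v,w$ be the ends of a lift of $a$, and let $vy$ and $wx$ be the boundary segments of the two triangles. If the triangles are nested, let the one at $v$ be the inner one. Slide $v$ to $y$ to obtain an arc $a'=yw$, and then slide $w$ to $x$ to obtain $a''=yx$. Both are non-separating, and both cross $b$ fewer times than $a$ does. (If $a$ crosses $b$ only once, then $a''=b$, because $a$ is non-separating.)

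If $a'$ is good, then $[a]=[a']=[b]$. Otherwise $\kappa(y)=\kappa(w)\neq\kappa(x)$, so $a''$ is good and $[a'']=[b]$. We must show that $[a]=[a'']$.

Let $\mathbb{S}'$ be the surface cut along $a'$. It is connected and has positive rank. In $\mathbb{S}'$, the arc $a$ cuts off a single corner $y$, and $a''$ cuts off a single corner $w$. If these corners lie on different copies of $a'$, then for reasons of orientation they are not adjacent. So $a$ and $a''$ are disjoint, and we are done.

Otherwise $v,y,w,x$ are consecutive along $\partial\mathbb{S}'$. An arc of $\mathbb{S}'$ is disjoint from $a$ unless it ends at $y$, and disjoint from $a''$ unless it ends at $w$. Choose a non-separating arc $s_v$ of $\mathbb{S}'$ from $v$ to a marked point $z\notin\{y,w\}$, with its initial end next to $vy$. This is possible: take $z$ to be a puncture or on another boundary component if there is one. If there is none, $\mathbb{S}'$ has positive genus, and we take $z$ on the other copy of $a'$.

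Slide the initial end to obtain $s_y$ and then $s_w$. Colors now refer to the lifts of these arcs that share the endpoint $z$. There are three cases.
\begin{itemize}
\item If $\kappa(z)\neq\kappa(y)$, then $s_y$ and $s_w$ are good, and $[a]=[s_w]=[s_y]=[a'']$.
\item If $\kappa(z)=\kappa(y)$, then $s_v$ is good. If $v$ and $w$ are distinct points of $\mathbb{S}'$, it is disjoint from both $a$ and $a''$.
\item Suppose that $\kappa(z)=\kappa(y)$ and that $v=w$ in $\mathbb{S}'$. Then this boundary component has two sides, and the side before $v$ is a translate of $yw$, so its ends have the same color. Sliding $s_v$ back along it gives a second good arc $s$, which starts at the corner $y$. Hence $[a]=[s_v]=[s]=[a'']$.
\end{itemize}
This completes both inductions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:color}}
Every good triangulation contains a good cut system. By Lemma \ref{lem:poly}, the good triangulations that contain a given good cut system form a non-empty set that is connected by good flips.

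Two systems that differ in one arc have a common part, which cuts the surface into a richly colored surface of rank one. By Proposition \ref{prop:cut}, we may therefore assume that the surface is a once-punctured polygon or an annulus. A cut system is then a single \emph{bridging arc}. We must show that all good bridging arcs determine the same component of the flip graph.

First let $b,b'$ be disjoint. They cut the surface into polygons $F_1$ and $F_2$. If each has at least three colors, then $b$ and $b'$ lie in a common good triangulation. Otherwise, say $F_1$ has only two colors. Both occur on $b$, so richness forces $F_2$ to have at least four. Then $F_2$ has a good triangulation with a diagonal $d$ separating $b$ from $b'$: if $b$ and $b'$ are sides of one triangle, apply Lemma \ref{lem:poly}(i) at their common vertex. The arc $d$ is bridging. Each of the pairs $\{b,d\}$ and $\{d,b'\}$ cuts the surface into polygons with at least three colors. So $b$, $d$ and $b'$ determine the same component.

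It remains to join any two good bridging arcs by a chain of successively disjoint ones. In a punctured polygon they are all disjoint. In an annulus with $m\geq n$ marked points on the two boundary components, a lifted bridging arc is a pair $(i,j)\in\mathbb{Z}^2$. The arcs $(i,j)$ and $(i',j')$ are disjoint whenever $0\leq i'-i\leq m$ and $0\leq j'-j\leq n$. At least one of $(i,j)$ and $(i+1,j)$ is good.

If $m\geq2$, it follows that the good arcs with a given $j$ are chained together, and that a good $(i,j)$ is disjoint from a good arc $(i,j+1)$ or $(i+1,j+1)$. If $m=n=1$, a good fundamental polygon is a quadrilateral with four colors. So both neighbors of a good arc are good, and all bridging arcs are good. \qed

\section{The Fibers of the Monodromy Map}

\subsection{Proof of Theorem \ref{thm1}}
Part (a) follows from Corollary \ref{cor:flips} and Theorem \ref{thm:color}. For part (b) we need to change the principal framing.

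\begin{lem}\label{lem:sign}
Let $\beta$ be a rich principal framing of $P$, and let $p$ be a loxodromic puncture. Suppose that $\beta$ is non-constant on the lifts of $\mathbb{M}\setminus\{p\}$. Let $\beta'$ be obtained by choosing the other asymptotic value at $p$. Then $P\to Q$ for some $Q$ with principal framing $\beta'$.
\end{lem}

\begin{proof}
By Lemmas \ref{lem:exist} and \ref{lem:poly}, there is a good triangulation $T$ with no loop at $p$. By Corollary \ref{cor:flips}, we may assume that $P$ is based on $T$, with all weights greater than $2\pi$. Normalize so that $\beta(\tilde p)=\infty$ and $\beta'(\tilde p)=0$. Let $z_k\in\mathbb{C}$, for $k\in\mathbb{Z}$, be the values at the successive neighbors of $\tilde p$, numbered so that $z_k\to0$ as $k\to+\infty$.

The lune of the $k$-th edge at $\tilde p$ consists of rays from $z_k$ in the directions $e^{i\phi}$, for $\phi$ in an interval $I_k$. After a reflection if necessary, the intervals $I_k$ tile $\mathbb{R}$ in increasing order. The maximal disk of such a ray is a half-plane
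\[ H_\phi=\{\re(e^{-i\phi}f)>h(\phi)\},\qquad h(\phi)=\re(e^{-i\phi}z_k). \]
The union $G$ of these disks consists of the triangles and lunes at $\tilde p$, together with a part of height $\pi/2$ of each opposite lune. As there is no loop at $p$, the quotient of $G$ by the stabilizer of $\tilde p$ embeds in $P$.

For $r>\max(0,h(\phi))$, label by $(\phi,r)$ the point of $H_\phi$ where $f=re^{i\phi}$. Distinct labels give distinct points, since $H_\phi$ and $H_{\phi'}$ are disjoint when $|\phi-\phi'|\geq\pi$. A generator of the stabilizer acts by $(\phi,r)\mapsto(\phi+\alpha,tr)$, where $\alpha>0$ and $0<t<1$.

Renumber and rescale so that $z_0=1$ and $|z_k|<1$ for all $k>0$. Shift $\phi$ so that $0$ is the largest multiple of $2\pi$ in $I_0$. By continuity of $h$, it is not the right endpoint of $I_0$. Thus $h(\phi)=\cos\phi$ for small $\phi>0$. Moreover $h<1$ on $(0,\infty)$, and $|h|$ decays exponentially.

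For small $\epsilon>0$ we can therefore choose a function $r(\phi)>h(\phi)$ on $(0,\infty)$ such that:
\begin{itemize}
\item its graph begins with a circular arc tangent to the unit circle at $1$;
\item $-\epsilon\leq(\log r)'<0$, and this derivative is constant for large $\phi$.
\end{itemize}
The graph is injectively developed, because $r$ is strictly decreasing. For small $\epsilon$ we have $r(\phi+\alpha)>t\,r(\phi)$, so it is disjoint from its translates. It also goes arbitrarily deep into the end at $p$. It is thus a tame graftable arc from a neighbor of $p$ to $p$, with value $0=\beta'(\tilde p)$ at $p$. By Lemma \ref{lem:tame}, grafting along it sufficiently many times makes $\beta'$ principal.
\end{proof}

Under hypothesis (b), the lemma applies at every loxodromic puncture $p$. Indeed, suppose that $\beta$ were constant on the lifts of the other marked points. That value would be fixed by $\rho$, so it would be one of the two values at each lift of $p$. One of the asymptotic framings would then be constant, and hence not rich.

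We can therefore change the principal framing of $P$, one puncture at a time, until it is a principal framing of $P'$. Part (a) now applies. \qed

\begin{proof}[Proof of Corollary \ref{cor:generic}]
In the cross-ratio coordinates of a triangulation, the peripheral multipliers are non-constant monomials. So for almost every $\hat\rho$ all punctures are loxodromic, and all structures in the fiber have the same asymptotic values. Fix a choice of fixed points at the punctures and two distinct points of $F_\infty$. Equality of their values is an algebraic condition, and it fails for hyperbolic structures with geodesic boundary. There are countably many such conditions. Hence, for almost every $\hat\rho$, all asymptotic framings are injective, and Theorem \ref{thm1}(b) applies.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Normalize the three values to be $0,1,\infty$. The monodromy permutes them, so it is finite, and there is no loxodromic puncture. Pass to the finite cover $Z$ of $P$ on which $f$ is single-valued. There $f$ is a local homeomorphism with no other asymptotic values, so it is a covering over $\cp\setminus\{0,1,\infty\}$.

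For any marked surface $Z$ with such a map, let $\Gamma(Z)$ be the set of isotopy classes of essential graftable arcs. Call an arc \emph{real} if it is a component of the one-manifold $f^{-1}(\mathbb{R}\cup\{\infty\})$. These components are the edges of the classical line-complex picture of Nevanlinna \cite[Chapter XI]{Nev}.

Let $a$ be a graftable arc. Its image joins two of the three values. So there is an isotopy of $\cp$, fixing all three, whose final map $\phi$ takes this image onto an arc of the real circle. The isotopy lifts to $Z$, and the lift $\hat\phi$ takes $a$ to a real arc. Hence the classes in $\Gamma(Z)$ are pairwise disjoint.

The map $\hat\phi$ extends, by $\phi$ on the inserted sphere, to a homeomorphism from the grafting along $a$ to the grafting along $\hat\phi(a)$. This homeomorphism covers $\phi$ and respects the markings, so it preserves $\Gamma$. Grafting along a real arc preserves the covering property, and replaces that arc by three parallel real arcs, leaving the other components unchanged. So grafting along $a$ preserves both the covering property and $\Gamma$.

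A grafting of $P$ lifts to finitely many graftings of $Z$. Therefore $\Gamma(Z)$ depends only on the grafting class of $P$. If $P$ is based on $T$, then $\Gamma(Z)$ contains the lift of $T$, and equals it because a triangulation is maximal. So different triangulations give different classes. By Proposition \ref{prop:tri}, every class contains a structure based on a good triangulation. By Lemma \ref{lem:same}, each good triangulation gives exactly one class. This is the required bijection.

For the hexagon with values $0,1,\infty,0,1,\infty$, the three long diagonals are bad. There are exactly two good triangulations, given by the two inscribed triangles, and hence two classes.

For the four-punctured sphere, take trivial monodromy and values $0,1,\infty,\infty$. Join the first two punctures by two arcs that separate the other two, and join each of the others to the first two. This triangulation is good, and so are its infinitely many images under the pure mapping class group. \qed

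\subsection{Proof of Theorem \ref{thm3}}
Grafting preserves the monodromy and the asymptotic values, which gives one implication. For the other, by Proposition \ref{prop:tri} we may assume that $P$ and $P'$ are based on triangulations, with weights greater than $2\pi$. Their principal framings then take at least three values, and their developing maps omit only asymptotic values.

Choose $z\in\cp$ that is not an asymptotic value and is not fixed by any non-trivial element of $\rho(\pi_1(\Sigma))$. In each structure, mark a regular point with a lift of value $z$. After an isotopy, these lifts coincide. We then have two structures on the enlarged marked surface with the same monodromy and asymptotic values.

\vspace{.05in}
\emph{Claim. An asymptotic framing with at least three values at the old marked points is rich on the enlarged surface.}
\vspace{.05in}

Suppose that a good fundamental polygon has at most three values. It has both old and new vertices, and the two kinds have different values. Its side pairings generate the fundamental group. There are two cases.

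Suppose first that the new vertices have a single value. Then a pairing of sides that contain a new vertex has trivial monodromy. Any other pairing preserves the two old values of the polygon. So there are at most two old values in all.

Suppose instead that the new vertices have two values $z_1,z_2$, and the old vertices have a single value $A$. Let $g$ be the unique element of the monodromy group with $gz_1=z_2$. Every pairing has monodromy $1$ or $g^{\pm1}$. If $g$ does not fix $A$, it can only pair two sides with values $z_1,z_2$, and then $g^2=1$. Again there are at most two old values. This proves the claim.

\vspace{.05in}
If no puncture is loxodromic, Theorem \ref{thm1}(a) now applies. Otherwise, the asymptotic framings are the vertices of a cube. We check that those with at least three old values are connected by edges of this cube.

If $\rho$ preserves a pair of points, this is the pair fixed by every loxodromic element. The principal framing of $P$ has an old value outside the pair. That value belongs to a marked point that is not a loxodromic puncture, so it is shared by all the framings, and its orbit is infinite. Thus every framing has at least three old values. If $\rho$ preserves no pair, a framing with fewer than three old values is constant on the old points, at the unique fixed point of $\rho$. There is at most one such framing, and a cube remains connected when one vertex is removed.

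Since the orbit of $z$ is infinite, Lemma \ref{lem:sign} applies along a path between the two principal framings. Theorem \ref{thm1}(a) finishes the proof. \qed

\subsection{Proof of Theorem \ref{thm4}}
Let $P,P'$ be branched structures on a closed surface $S$, with the same holonomy $\rho$. Each point of $P$ or $P'$ determines a $\rho(\pi_1(S))$-orbit of values, and these orbits are countable. We call a choice of points \emph{generic} if their orbits are distinct from each other and from those of all the points chosen before.

A closed bubble takes every value, except those of its two vertices, at a regular point. First bubble both structures along sufficiently many small disjoint arcs with generic endpoints. We can then pair each branch point of either structure with its own regular point of the other, so that suitable lifts have the same value.

Next, triangulate each structure finely, by arcs with circular ends, so that every triangle is injectively developed. Arrange that the paired points are pairwise non-adjacent vertices, and that the other vertices are generic and at least four in number. Pair each of these other vertices with a point of the other structure that has the same value. After a perturbation this point lies inside a triangle, which we subdivide.

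After an isotopy, the two vertex sets become the same set $V$, and the two developing maps agree on its lifts. So $P$ and $P'$ are structures in $\mathcal{P}(S,V)$ with the same monodromy and asymptotic framing $\beta$.

Color each lift of a point of $V$ by the orbit of its value. This coloring is rich, since every fundamental polygon has a vertex over each point of $V$. Both triangulations are good for it. An arc that is good for this coloring is good for $\beta$, and joins two distinct points of $V$.

By Lemma \ref{lem:strip}(ii), grafting along the arcs of the two triangulations gives structures based on them. By Theorem \ref{thm:color}, the triangulations are joined by flips that are good for the coloring. Lemmas \ref{lem:flip} and \ref{lem:same} then give a common grafting. Every arc used joins two distinct points of $V$, so it is an embedded compact arc in $S$, and grafting along it is a bubbling. \qed

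\end{document}
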